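\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\PP{{\mathbb P}}
\newcommand\DD{{\mathbb D}}
\newcommand\Sph{{\mathbb S}}
\newcommand\cO{{\mathcal O}}
\newcommand\cE{{\mathcal E}}
\newcommand\eps{\varepsilon}
\newcommand\Otop{\Omega^{\mathrm{top}}}
\newcommand\Kthree{\mathrm{K3}}

\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\sign{sign}
\DeclareMathOperator\ks{ks}
\DeclareMathOperator\Sq{Sq}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lema}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{obs}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\title[Homotopy equivalent conjugate surfaces]{Homotopy equivalent projective surfaces and cyclotomic tuples of topological types}
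\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{14J80, 14F45, 57K40, 57R67, 57R90}
\keywords{Conjugate varieties, algebraic surfaces, homotopy type, spin bordism}

\begin{document}

\begin{abstract}
We show that the homotopy type of a smooth complex projective surface does not determine its
homeomorphism type. For every $r\geq1$ we construct $2^r$ conjugate surfaces of general type, with finite
fundamental group, which are simple homotopy equivalent and pairwise non-homeomorphic. For every odd prime $p$
we also find a surface with fundamental group $(\ZZ/p)^4$ whose conjugates have exactly $(p-1)/\gcd(4,p-1)$
homotopy types. The surfaces are zero loci of rank two bundles, and they are distinguished by their classes
in a twisted spin bordism group.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety and let $\sigma\in\Aut(\CC)$. Applying $\sigma$ to the
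equations of $X$ yields the \emph{conjugate} variety $X^\sigma$. The two varieties have the same \'etale
invariants, but Serre~\cite{Serre64} discovered that their fundamental groups may differ.
Abelson~\cite{Abelson} found projective conjugates with the same finite non-abelian fundamental group and
different homotopy types. He also found conjugates which are homotopy equivalent and not homeomorphic, but these
are only quasi-projective. Following work of Charles~\cite{Charles}, Schreieder~\cite{Schreieder} obtained
non-homeomorphic conjugates which are simply connected in every dimension at least~$4$, and with any projective
fundamental group in dimension at least~$10$.

Surfaces are more rigid. Closed smooth oriented $4$-manifolds with trivial or finite cyclic fundamental group
are homeomorphic as soon as they are homotopy equivalent~\cite{Freedman,HK93c}. For other groups this fails.
The standard examples are products of lens spaces with a circle, see~\cite{KPR}, and these are non-K\"ahler
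Hopf surfaces. Further examples, with quaternionic or infinite dihedral fundamental group, were obtained by
Teichner~\cite{TeichnerThesis,TeichnerStar} by surgery, and the phenomenon was studied systematically by
Kasprowski, Nicholson and Vesel\'a~\cite{KNV}. Surgery does not provide algebraic structures, and it leaves
the following problem: \emph{are homotopy equivalent smooth projective surfaces homeomorphic?}
To the best of our knowledge it has remained open, for conjugate surfaces as well as in general.

In this paper we answer it in the negative. Theorem~\ref{thm:main} provides arbitrarily large tuples of
conjugate surfaces, with ample canonical class and finite fundamental group, which are simple homotopy
equivalent and pairwise non-homeomorphic. They remain non-homeomorphic after connected sum with copies of
$\Sph^2\times\Sph^2$. Thus the second phenomenon of Abelson occurs for projective varieties in the lowest
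possible dimension. Theorem~\ref{thm:abelian} shows that the first one occurs for surfaces with finite
\emph{abelian} fundamental group, and gives the exact number of topological types among their conjugates.

The main construction replaces any union of surfaces, equipped with a $G$-covering and a parity condition on
the canonical class, by a connected surface with fundamental group $G$ and essentially the same bordism class.
We apply it to an Enriques surface together with some quotients of products of curves. Conjugation multiplies
the odd torsion part of the class by the inverse square of the cyclotomic character. An automorphism of $G$
undoes this, but only by moving the Enriques surface to another conjugacy class of involutions. This move
changes the homeomorphism type and not the homotopy type.

Several ingredients are known. The technique of separating conjugates by a finite invariant on which the Galois
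group acts through roots of unity appears in~\cite{Abelson} and, with linking numbers on plane curve
complements, in~\cite{ACM}. The ambient varieties are of Godeaux--Serre type~\cite{Serre58}. The surgery in
\S\ref{sec:surgery} is Teichner's star construction~\cite{TeichnerStar}. Stable rigidity for groups with
dihedral Sylow $2$-subgroup is settled in~\cite{KNV}, and we claim no novelty for the purely topological
statements of \S\ref{sec:enriques} and \S\ref{sec:surgery}. We prove them in the form that we need.

The paper is organized as follows. In \S\ref{sec:construction} we construct surfaces with prescribed
fundamental group and bordism class. In \S\ref{sec:invariants} we study how this class behaves under
conjugation, homeomorphism and homotopy equivalence. The main theorem is proved in \S\ref{sec:tuples}.
Finally, \S\ref{sec:abelian} deals with abelian groups and closes with a question.

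\section{Construction of surfaces with a prescribed bordism class}\label{sec:construction}

We write $e(M)$, $\sign(M)$ and $\ks(M)$ for the Euler characteristic, the signature and the
Kirby--Siebenmann invariant of a closed oriented $4$-manifold. Conjugate surfaces have the same Chern numbers,
hence the same $e$ and $\sign$.

\subsection{Twisted spin bordism}\label{sec:bordism}
\mbox{}

Fix a non-trivial finite group $G$ and a character $\eps:G\to\{\pm1\}$, possibly trivial. By a
\emph{$G$-covering} we mean a principal $G$-bundle, not necessarily connected. A $G$-covering of $M$ defines a
flat complex line bundle $\eps_M$, and a class $c(M)\in H_4(G;\ZZ)$ if $M$ is a closed oriented $4$-manifold.
Viewing $\eps$ in $H^1(G;\FF_2)$, the class $w_2(\eps_M)$ is the pull-back of $\eps^2$.

A \emph{$(G,\eps)$-manifold} is an oriented manifold $M$ with a $G$-covering and a spin structure on
$TM\oplus\eps_M$. Let $\Omega(G,\eps)$ be the bordism group of closed smooth $(G,\eps)$-manifolds of
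dimension~$4$, and let $\Otop(G,\eps)$ be its topological version. Homomorphisms of groups which commute with
the characters induce maps between them. They are spin bordism groups of the Thom space of $\eps$ over $BG$, so
there is an Atiyah--Hirzebruch spectral sequence with
\[
E^2_{i,j}=H_i(G;\Omega_j^{\mathrm{Spin}}),\qquad
\Omega_j^{\mathrm{Spin}}=\ZZ,\ \ZZ/2,\ \ZZ/2,\ 0,\ \ZZ\quad\text{for }j=0,\dots,4.
\]
The last group is generated by the K3 surface, of signature $-16$. The topological coefficients are the same,
except that the last generator is Freedman's $E_8$-manifold $M_{E_8}$, with $\sign=-8$ and $\ks=1$.
In particular, $\Omega(G,\eps)/\ZZ[\Kthree]$ is finite.

If $P\subset G$ is a subgroup of odd order, the spectral sequence shows that
$(\sign,c):\Omega(P,1)\to16\ZZ\oplus H_4(P;\ZZ)$ is an isomorphism. For $c\in H_4(P;\ZZ)$ we denote by
$\bar c\in\Omega(G,\eps)$ the image of the element $(0,c)$. It has odd order, and it is represented by any spin
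manifold of signature zero with a $P$-covering of class $c$, whatever its spin structure.

\subsection{Zero loci of rank two bundles}
\mbox{}

We use the Hartshorne--Serre correspondence in the following form~\cite[Theorem~1.1]{Arrondo}. Let $Y$ be a
smooth subscheme of pure codimension~$2$ in a smooth variety $W$, and let $\Lambda$ be a line bundle with
$\Lambda|_Y\cong\det N_{Y/W}$ and $H^2(W,\Lambda^{-1})=0$. Then $Y$ is the zero scheme of a section of a rank
two bundle with determinant~$\Lambda$.

\begin{prop}\label{prop:construction}
Let $Y$ be a smooth projective surface over $\overline\QQ$, possibly disconnected, with a $G$-covering such that
$K_Y\cong\theta^2\otimes\eps_Y$ for some line bundle $\theta$. There is a sequence of smooth connected projective
surfaces $S_m$ over $\overline\QQ$, with ample canonical class and with $G$-coverings, such that for every
$\sigma\in\Aut(\CC)$:
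\begin{enumerate}[label=\rm(\arabic*)]
\item\label{c1} the $G$-covering of $S_m^\sigma$ is its universal covering;
\item\label{c2} $S_m^\sigma$ and $Y^\sigma$ have structures of $(G,\eps)$-manifolds, with these coverings, for which
$[S_m^\sigma]-[Y^\sigma]\in\ZZ[\Kthree]$ in $\Omega(G,\eps)$;
\item\label{c3} $\sign(S_m)\to-\infty$ and $e(S_m)+\frac{11}{8}\sign(S_m)\to+\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
All the algebraic choices below are made over $\overline\QQ$.

\emph{Step 1: a fourfold containing $Y$.} Let $\pi:\tilde Y\to Y$ be the covering. Choose a line bundle $H$ on $Y$
such that $\pi^*H$ is very ample and $H\otimes\theta$ is globally generated. Put
$V=H^0(\tilde Y,\pi^*H)^\vee\oplus\CC[G]^5$. The two line bundles give an equivariant embedding
\[
\tilde Y\hookrightarrow\tilde X:=\PP(V)\times\PP^N,
\]
where $N\geq1$ and $G$ acts trivially on $\PP^N$. Every eigenspace of a non-trivial element of $G$ has codimension at
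least~$5$ in $V$. Hence the locus where the action is not free has codimension at least~$5$, and it misses $\tilde Y$.

Let $X=\tilde X/G$ and $n=\dim X$. The bundle $\cO(|G|,1)$ descends to an ample line bundle $A$ on $X$. Take $d\geq3$
such that $\mathcal I_Y\otimes A^d$ is globally generated, and let $W\subset X$ be cut out by $n-4$ general sections of
it. Then $W$ misses the image of the non-free locus, and it is smooth away from $Y$ by Bertini's theorem. Along $Y$,
the differentials of the equations are $n-4$ general members of a generating space of sections of
$N_{Y/X}^\vee\otimes A^d$, which has rank $n-2$. They can only be dependent in codimension~$3$, so they are independent
everywhere on $Y$. Therefore $W$ is a smooth fourfold. Its preimage $\tilde W$ is a smooth complete intersection of
ample divisors in $\tilde X$. By the Lefschetz theorem it is connected and simply connected, and so is each
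$\tilde W^\sigma$. Thus $\pi_1(W^\sigma)\cong G$.

\emph{Step 2: a bundle.} The bundle $\cO(-1,1)$ descends to a line bundle $\Theta$ on $W$ with $\Theta|_Y\cong\theta$.
Put $\Lambda=K_W^{-1}\otimes\Theta^2\otimes\eps_W$, so that $\Lambda|_Y\cong\det N_{Y/W}$ by adjunction. By Serre
duality, $H^2(W,\Lambda^{-1})$ is dual to $H^2(W,\Theta^2\otimes\eps_W)$, which is a direct summand of
$H^2(\tilde W,\cO(-2,2))$. By the Koszul resolution, the latter vanishes provided that
\[
H^{2+i}\bigl(\tilde X,\cO(-2-id|G|,\,2-id)\bigr)=0\qquad\text{for }0\leq i\leq n-4.
\]
For $i=0$ this holds because $\cO(-2)$ is acyclic on $\PP(V)$. For $i\geq1$ both degrees are negative, so there is
cohomology only in degree $n>2+i$. Hence $Y$ is the zero scheme of a section of a rank two bundle $F$ with
$\det F=\Lambda$. As $Y$ is smooth, this section is transverse to the zero section.

\emph{Step 3: the surfaces.} For $m$ large, $F\otimes A^m$ is a quotient of a direct sum of copies of a very ample
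line bundle. Let $S_m$ be the zero locus of a general section $f$. It is a smooth surface, and
$K_{S_m}=(\Theta^2\otimes\eps_W\otimes A^{2m})|_{S_m}$ is ample for $m$ large.

To prove~\ref{c1} we recall the argument of Griffiths~\cite{Griffiths}. The quotient metric on $F\otimes A^m$ is
Griffiths positive. At any point of $W\setminus S_m$, the Levi form of $\log|f|^2$ is therefore negative definite on
the subspace $\{\xi:\nabla_\xi f\in\CC f\}$, whose complex dimension is at least~$3$. After a small perturbation, this
function is Morse with all indices at least~$3$. So $W$ is obtained from a tubular neighborhood of $S_m$ by attaching
cells of dimension at least~$3$. Hence $S_m$ is connected and $\pi_1(S_m)\cong\pi_1(W)$. The same argument applies
after conjugation.

If $a=c_1(A)^4>0$, the adjunction sequence gives $c_1^2(S_m)\sim4am^4$ and $e(S_m)\sim3am^4$. Thus
$\sign(S_m)\sim-\frac23am^4$, and~\ref{c3} follows.

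\emph{Step 4: the bordism class.} The determinant of $TW\oplus F\oplus\eps_W$ is a square, so we can fix a spin
structure on this bundle. For a space $B$, let $h_*(B)$ be the bordism group of closed manifolds $M$ with a map to
$W\times B$ and a spin structure on the sum of $TM$ and the pull-back of $F\oplus\eps_W$. This is a homology theory
with $h_j(\mathrm{pt})=0$ for $j<0$.

An element of $h_8(\CC\PP^\infty)$ is represented by such a manifold $M$ together with a line bundle $L$. Let
$Z\subset M$ be the zero set of a transverse smooth section of $F\otimes L$. Then
\[
(TM\oplus F\oplus\eps)|_Z\cong(TZ\oplus\eps)\oplus\bigl(F\oplus(F\otimes L)\bigr)|_Z .
\]
The last summand has determinant $(\Lambda\otimes L)^2$, and hence a canonical spin structure. This makes $Z$ a
$(G,\eps)$-manifold. Since the construction also applies to bordisms, we obtain a homomorphism
\[
\Phi:h_8(\CC\PP^\infty)\to\Omega(G,\eps),\qquad\Phi[W,\cO]=[Y],\qquad\Phi[W,A^m]=[S_m].
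\]
Let $\Psi_k$ be the endomorphism of $h_8(\CC\PP^\infty)$ given by $L\mapsto L^k$, and let $q$ be the order of
$\Omega(G,\eps)/\ZZ[\Kthree]$. The reduced group $\tilde h_8(\CC\PP^\infty)$ has a natural filtration whose quotients
are subquotients of $H_{2j}(\CC\PP^\infty;h_{8-2j}(\mathrm{pt}))$, for $1\leq j\leq4$. On these, $\Psi_q$ is
multiplication by $q^j$. Therefore $\prod_{j=1}^4(\Psi_q-q^j)=0$ on the reduced group, and $\Psi_{q^4}=\Psi_q^4$ maps
it into $q\,\tilde h_8(\CC\PP^\infty)$. If $q^4$ divides $m$, it follows that
\[
[S_m]-[Y]=\Phi\Psi_m\bigl([W,A]-[W,\cO]\bigr)\in q\,\Omega(G,\eps)\subset\ZZ[\Kthree].
\]
The integer $q$ depends only on $(G,\eps)$, so the same holds for all conjugates. We let $m$ run over the large
multiples of $q^4$.
\end{proof}

\subsection{Tori and Fermat curves}\label{sec:fermat}
\mbox{}

Let $p$ be an odd prime, $P$ a finite $\FF_p$-vector space, and $\delta:H^1(-;\FF_p)\to H^2(-;\FF_p)$ the Bockstein
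map. We identify $H^1(P;\FF_p)$ with the dual of $P$, and we define two kinds of classes in $H_4(P;\ZZ)$.

For $v_0,\dots,v_3\in P$, let $T(v_0,\dots,v_3)$ be the image of the fundamental class of $\ZZ^4$ under the map which
sends the standard basis to these vectors. It is an alternating multilinear function of them.

Let $y,y'\in H^1(\ZZ/p\times\ZZ;\FF_p)$ be the two projections. The group
$H_4(\ZZ/p\times\ZZ;\ZZ)=H_3(\ZZ/p;\ZZ)\otimes H_1(\ZZ;\ZZ)$ has a unique generator $\ell$ with
$\langle y\,y'\,\delta y,\ell\rangle=1$. For $v,v'\in P$, let $L(v,v')$ be the image of $\ell$ under
$(1,0)\mapsto v$, $(0,1)\mapsto v'$. Since $-1$ acts trivially on $H_3(\ZZ/p;\ZZ)$, one has $L(-v,-v')=-L(v,v')$.
Since $\delta y'=0$, for classes $z,z',z'',z_i\in H^1(P;\FF_p)$ one has
\begin{equation}\label{eq:pairings}
\begin{aligned}
\langle z_0z_1z_2z_3,T(v_0,\dots,v_3)\rangle&=\det\bigl(z_i(v_j)\bigr),\\
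\langle z\,z'\,\delta z'',L(v,v')\rangle&=\bigl(z(v)z'(v')-z(v')z'(v)\bigr)\,z''(v).
\end{aligned}
\end{equation}
The classes $z_0z_1z_2z_3$ vanish on $L(v,v')$, and the classes $z\,z'\,\delta z''$ vanish on $T(v_0,\dots,v_3)$.

\begin{lema}\label{lem:blocks}
Any sum of classes $T(v_0,\dots,v_3)$ and $L(v,v')$ equals $c(Y)$ for a $P$-covering of a smooth projective surface
$Y$ over $\overline\QQ$, possibly disconnected, such that $\sign(Y)=0$ and $K_Y$ is a square.
\end{lema}

\begin{proof}
An abelian surface realizes $T(v_0,\dots,v_3)$. For the other classes it is enough to find a parallelizable projective
surface $Y$ and a map $\pi_1(Y)\to\ZZ/p\times\ZZ$ which sends $[Y]$ to a non-zero multiple of $\ell$. Indeed, a union of
copies of $Y$ then realizes $\ell$, its signature is zero, and $K_Y$ is a square because $w_2(Y)=0$.

Let $C$ be the Fermat curve $x_1^p+x_2^p+x_3^p=0$ and $\zeta=e^{2\pi i/p}$. Let $\gamma_j$ multiply $x_j$ by $\zeta$.
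These maps generate a group $\Gamma\cong(\ZZ/p)^2$, with $\gamma_1\gamma_2\gamma_3=1$. Define
$\varphi,\psi:\Gamma\to\ZZ/p$ by the values $(1,1,-2)$ and $(1,-1,0)$ on $(\gamma_1,\gamma_2,\gamma_3)$. Let
$\gamma\in\Gamma$ act on the disk $\DD^2$ as $\zeta^{\varphi(\gamma)}$. The diagonal action on $C\times\DD^2$ is free
outside the three orbits $\{x_j=0\}\times\{0\}$, whose stabilizers are the groups $\langle\gamma_j\rangle$. Hence
$N=(C\times\Sph^1)/\Gamma$ is bordant over $B\Gamma$ to the union of the three lens spaces
$\Sph^3/\langle\gamma_j\rangle$.

Both $\gamma_1$ and $\gamma_2$ act on their spheres $\Sph^3\subset\CC^2$ as the scalar $\zeta$. Under $\psi$, the first
two lens spaces therefore give the same generator of $H_3(\ZZ/p;\ZZ)$, and the third gives zero. Thus
$\psi_*[N]\neq0$. Finally, let $C'\cong\Sph^1\times\Sph^1$ be an elliptic curve over $\overline\QQ$, on which $\gamma$
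acts as the translation by $(\zeta^{\varphi(\gamma)},1)$. The projective surface $Y=(C\times C')/\Gamma$ is
diffeomorphic to $N\times\Sph^1$, so it has the required properties.
\end{proof}

\section{Topological invariants of conjugate surfaces}\label{sec:invariants}

\subsection{The fundamental class}
\mbox{}

Let $\chi$ be the cyclotomic character, so that $\sigma(\zeta)=\zeta^{\chi(\sigma)}$ for every root of unity $\zeta$.

\begin{lema}\label{lem:galois}
If $Y$ is a smooth projective surface with a $G$-covering, then $c(Y^\sigma)=\chi(\sigma)^{-2}c(Y)$.
\end{lema}

\begin{proof}
We may assume that $Y$ is connected. Let $n=|G|$ and $\zeta=e^{2\pi i/n}$. The elements of $H_4(G;\ZZ)$ are separated
by the classes $\eta\in H^4(G;\ZZ/n)$. The covering pulls $\eta$ back to a class $\eta_Y$ in \'etale cohomology. By
the comparison theorem,
\[
\eta_Y\otimes\zeta\otimes\zeta=\langle\eta,c(Y)\rangle\,[\mathrm{pt}]
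\quad\text{in }H^4_{\text{\'et}}(Y,\mu_n^{\otimes2}).
\]
The projection $Y^\sigma\to Y$ is an isomorphism of schemes, compatible with the coverings. It takes $\eta_Y$ to
$\eta_{Y^\sigma}$, the class of a point to the class of a point, and $\zeta$ to $\sigma(\zeta)$. Hence
$\chi(\sigma)^2\langle\eta,c(Y^\sigma)\rangle=\langle\eta,c(Y)\rangle$.
\end{proof}

\subsection{Enriques classes}\label{sec:enriques}
\mbox{}

An Enriques surface has signature $-8$, and its canonical bundle is the flat bundle defined by its K3 covering. It is
therefore a $(\ZZ/2,\eps)$-manifold, where $\eps$ is the non-trivial character.

\begin{lema}\label{lem:Z2}
For $\eps$ non-trivial, $\sign$ is injective on $\Omega(\ZZ/2,\eps)$, and $(\sign,\ks)$ is injective on
$\Otop(\ZZ/2,\eps)$.
\end{lema}

\begin{proof}
In both spectral sequences $E^2_{4,0}=E^2_{1,3}=0$ and $E^2_{2,2}=E^2_{3,1}=\ZZ/2$. The differential
$E^2_{3,1}\to E^2_{1,2}$ is dual to $x\mapsto\Sq^2x+\eps^2x$, by~\cite[Theorem~3.1.3]{TeichnerThesis}. This map sends
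$\eps$ to $\eps^3\neq0$, so $E^\infty_{3,1}=0$. Hence $\ZZ[\Kthree]$, respectively $\ZZ[M_{E_8}]$, has index at
most~$2$. An Enriques surface has $(\sign,\ks)=(-8,0)$, so it represents the other coset, and the two cosets have no
value of the invariants in common.
\end{proof}

Let $s\in G$ be an involution with $\eps(s)=-1$. We denote by $\cE_s\in\Omega(G,\eps)$ the class of an Enriques surface
with the $G$-covering induced by $\ZZ/2\cong\langle s\rangle\subset G$. By Lemma~\ref{lem:Z2}, it depends neither on the
surface nor on the spin structure, and $2\cE_s=[\Kthree]$. It depends only on the conjugacy class of $s$, since
conjugate involutions induce isomorphic coverings.

Let $\Delta_n\subset O(2)$ be the dihedral group of order $2n$ generated by the reflections $a(z)=\bar z$ and
$b(z)=e^{2\pi i/n}\bar z$, and let $\eps$ be the determinant.

\begin{prop}\label{prop:dihedral}
The classes $\cE_a$ and $\cE_b$ are different in $\Omega(\Delta_8,\eps)$.
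\end{prop}

\begin{proof}
Consider the disk bundle $X_n=E\Delta_n\times_{\Delta_n}\DD^2\simeq B\Delta_n$ and its circle bundle $\partial X_n$.
The lifts of the elements of $\Delta_n$ to the universal covering of the circle form the free product
$\langle a\rangle*\langle b\rangle$. Hence $\partial X_n\simeq B\langle a\rangle\vee B\langle b\rangle$. The map
$z\mapsto z^2$ is equivariant for the quotient $\Delta_{2n}\to\Delta_n$. It induces maps of pairs
\[
(X_8,\partial X_8)\xrightarrow{\ f_4\ }(X_4,\partial X_4)\xrightarrow{\ f_2\ }(X_2,\partial X_2)
\xrightarrow{\ f_1\ }(X_1,\partial X_1),
\]
which are homotopy equivalences on the circle bundles. Let $\Omega_*$ denote spin bordism twisted by $\eps$, regarded
as a homology theory for pairs of spaces over $X_1$.

We claim that the composite map is zero on $\Omega_5$. Each $f_n$ has degree~$2$ on the fibers, so it pulls the twisted
Thom class back to twice the twisted Thom class. By the Thom isomorphism, the map induced by $f_n$ on relative homology
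is twice a homomorphism. In particular it is zero with $\FF_2$ coefficients. Moreover, $H_4(\partial X_4;\ZZ)=0$, so
$H_5(X_4,\partial X_4;\ZZ)$ is a quotient of $H_5(\Delta_4;\ZZ)$. This group is killed by~$2$, see~\cite{Handel}, so
$f_4$ is zero on integral $H_5$.

The relative homology vanishes in degrees less than~$2$, and $\Omega_3^{\mathrm{Spin}}=0$. Thus
$\Omega_5(X_n,\partial X_n)$ has a natural filtration with three steps, whose quotients, from the top, are subquotients
of the relative groups $H_5(-;\ZZ)$, $H_4(-;\FF_2)$ and $H_3(-;\FF_2)$. The map $f_4$ is zero on the first quotient,
$f_2$ on the second and $f_1$ on the third. The claim follows.

Now let $\tau=\cE_a-\cE_b\in\Omega_4(\partial X_8)$. By the Mayer--Vietoris sequence of the wedge, $\tau=0$ would imply
that the Enriques class in $\Omega(\ZZ/2,\eps)$ comes from $\Omega_4^{\mathrm{Spin}}$. Its signature forbids this, so
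$\tau\neq0$. If $\tau$ vanished in $\Omega_4(X_8)=\Omega(\Delta_8,\eps)$, it would be the boundary of an element of
$\Omega_5(X_8,\partial X_8)$. By the claim, its image in $\Omega_4(\partial X_1)$ would be zero. This is impossible,
because $\partial X_8\to\partial X_1$ is a homotopy equivalence.
\end{proof}

\subsection{Homeomorphisms and homotopy equivalences}\label{sec:surgery}
\mbox{}

Two closed $4$-manifolds are \emph{stably} homeomorphic, or diffeomorphic, if they become so after connected sum with
copies of $\Sph^2\times\Sph^2$. We call a closed connected $(G,\eps)$-manifold of dimension~$4$ \emph{universal} if its
$G$-covering is the universal covering. Its structure is then a normal $1$-smoothing in the sense of
Kreck~\cite{Kreck}. By surgery on points and circles, every bordism class has a universal representative. We use three
known theorems on closed oriented $4$-manifolds.
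\begin{enumerate}[label=\rm(T\arabic*)]
\item\label{kreck} Universal $(G,\eps)$-manifolds with the same class in $\Otop(G,\eps)$ are stably homeomorphic
(\cite[Theorem~C]{Kreck}, see also~\cite[\S2.1]{KNV}).
\item\label{hk} Let $M$ and $M'$ be stably homeomorphic, with finite fundamental group and $e(M)=e(M')$. If
$M=M_0\#(\Sph^2\times\Sph^2)$, then $M$ and $M'$ are homeomorphic~\cite[Theorem~B]{HK93b}.
\item\label{gompf} Stably homeomorphic smooth manifolds are stably diffeomorphic~\cite{Gompf}.
\end{enumerate}

\begin{lema}\label{lem:model}
Let $M$ be a universal topological $(G,\eps)$-manifold. Let $(N_m)$ be a sequence of universal $(G,\eps)$-manifolds
which satisfies Proposition~{\rm\ref{prop:construction}\ref{c3}} and $[N_m]-[M]\in\ZZ[\Kthree]$. For $m$ large, $N_m$ is
homeomorphic to $M\#k\,\Kthree\#l(\Sph^2\times\Sph^2)$, where
\[
k=\tfrac1{16}\bigl(\sign(M)-\sign(N_m)\bigr),\qquad l=\tfrac12\bigl(e(N_m)-e(M)-22k\bigr).
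\]
\end{lema}

\begin{proof}
The hypothesis gives $[N_m]=[M]+k[\Kthree]$. The number $l$ is an integer because $e\equiv\sign\pmod2$. Both $k$ and
$l$ tend to $+\infty$. Once they are positive, \ref{kreck} and~\ref{hk} apply.
\end{proof}

\begin{prop}\label{prop:star}
Let $x\in\Otop(G,\eps)$, and let $s,s'\in G$ be involutions with $\eps(s)=\eps(s')=-1$. There are universal topological
$(G,\eps)$-manifolds $M$ and $M'$ with $[M]=x$ and $[M']=x+\cE_{s'}-\cE_s$, and an orientation-preserving simple homotopy
equivalence $M'\to M$.
\end{prop}

\begin{proof}
Let $R$ be the quotient of $\Sph^2\times\Sph^2$ by the product of the antipodal maps. It is the sphere bundle of three
copies of the tautological line bundle over the real projective plane. Its total Stiefel--Whitney class is therefore
$(1+\eps)^6$, and $w_2(R)=\eps^2\neq0$. Thus $R$ is a $(\ZZ/2,\eps)$-manifold. Its class is zero by Lemma~\ref{lem:Z2}.

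Let $R_0$ be the complement in $R$ of an open tubular neighborhood of a circle which generates $\pi_1(R)$. Then
$\pi_1(R_0)=\ZZ/2$. The topological normal invariants of $R_0$ relative to the boundary are the pairs
$(j,\kappa)\in\ZZ\oplus H^2(R_0,\partial R_0;\FF_2)$. Such a normal map changes the signature by $8j$ and the
Kirby--Siebenmann invariant by $j+\kappa^2$, see~\cite{KT}. Since $w_2(R)\neq0$, some class in $H^2(R;\FF_2)$ has
non-zero square. It restricts to zero on the circle, so it lifts to a relative class $\kappa$.

Consider the normal invariant $(0,\kappa)$. Its surgery obstruction lies in $L_4(\ZZ[\ZZ/2])\cong\ZZ^2$, which is
detected by the change of signature of the manifold and of its double covering~\cite[Theorem~13A.1]{Wall}. After gluing
back $\Sph^1\times\DD^3$ the manifolds are closed, so the second change is twice the first, and both vanish. Topological
surgery is available for finite groups~\cite[Chapter~11]{FQ}. It yields a homotopy equivalence $R_0^*\to R_0$ which is a
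homeomorphism on the boundary. This equivalence is simple, since the Whitehead group of $\ZZ/2$ is trivial.

The manifold $R^*=R_0^*\cup(\Sph^1\times\DD^3)$ is homotopy equivalent to $R$, so it is a $(\ZZ/2,\eps)$-manifold. It has
$(\sign,\ks)=(0,1)$. Let $R^*_s$ be the image of its class under $\ZZ/2\cong\langle s\rangle\subset G$. By
Lemma~\ref{lem:Z2}, $2R_s^*=0$ and $\cE_s=[M_{E_8}]+R^*_s$ in $\Otop(G,\eps)$. Hence
\[
\cE_{s'}-\cE_s=R^*_s+R^*_{s'}.
\]

Take a universal representative $M_0$ of $x$, and two disjoint circles in it with monodromies $s$ and $s'$. Define $M$
by replacing a tubular neighborhood of each circle by a copy of $R_0$, matching the directions of the circles. Define
$M'$ in the same way with $R_0^*$. By van Kampen's theorem the fundamental group is still $G$, because $s^2=s'^2=1$.
The two spin structures on $TR\oplus\eps$ restrict to the two spin structures over $\Sph^1\times\DD^3$, and the same
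holds for $R^*$. We choose those which match the structure of $M_0$. Each replacement is then the result of a bordism of
$(G,\eps)$-manifolds, obtained by attaching $\Sph^1\times\DD^3\times[0,1]$ to the disjoint union with $R$ or $R^*$. Thus
$[M]=x$ and $[M']=x+R^*_s+R^*_{s'}$. Finally, the maps $R_0^*\to R_0$ and the identity of the common part glue to a
homotopy equivalence, which is simple by the sum formula for Whitehead torsion.
\end{proof}

\section{Tuples of homotopy equivalent conjugate surfaces}\label{sec:tuples}

\subsection{The groups}\label{sec:groups}
\mbox{}

Fix distinct primes $p_1,\dots,p_r\equiv1\pmod4$. Let $D=(\ZZ/8)^r\rtimes\langle s\rangle$, where $s$ is an involution
which inverts the standard generators $\rho_1,\dots,\rho_r$. Define characters $\eps,x_1,\dots,x_r:D\to\{\pm1\}$ by
\[
\eps(s)=-1,\quad\eps(\rho_j)=1,\qquad x_i(s)=1,\quad x_i(\rho_j)=-1\iff i=j.
\]
For $I\subset\{1,\dots,r\}$ put $s_I=\bigl(\prod_{i\in I}\rho_i\bigr)s$. Every element of $D$ with $\eps=-1$ is an
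involution conjugate to some $s_I$.

Let $P_i$ be the $\FF_{p_i}$-vector space with a basis $v_0,v_1,v_2,v_3$ on which $D$ acts through the characters
$1,\ x_i,\ x_i\eps,\ \eps$, in this order. We omit the index $i$ from the basis. Put
\[
P=P_1\times\dots\times P_r,\qquad G=P\rtimes D,
\]
and regard the characters of $D$ as characters of $G$. Consider the classes
\[
c_i=T(v_0,v_1,v_2,v_3)+\sum_{j=1}^3L(v_j,v_0)+L(v_1+v_2,v_3)\in H_4(P_i;\ZZ),
\]
and $c_I=\sum_{i\notin I}c_i-\sum_{i\in I}c_i\in H_4(P;\ZZ)$.

\begin{lema}\label{lem:alpha}
For every $I$ there is $\alpha_I\in\Aut(G)$ which preserves $\eps$ and $P$, sends $s$ to $s_I$, and sends $c_I$ to
$c_\emptyset$.
\end{lema}

\begin{proof}
The automorphism of $D$ which fixes every $\rho_j$ and sends $s$ to $\rho_is$ exchanges $x_i$ and $x_i\eps$. It
preserves $\eps$ and the $x_j$ with $j\neq i$. Hence it extends to an automorphism $\alpha_i$ of $G$ which is the
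identity on $P_j$ for $j\neq i$, and which acts on $P_i$ by
\[
(v_0,v_1,v_2,v_3)\longmapsto(-v_0,-v_2,-v_1,-v_3).
\]
Since $T$ is alternating and $L(-v,-v')=-L(v,v')$, it sends $c_i$ to $-c_i$. Take $\alpha_I=\prod_{i\in I}\alpha_i$.
\end{proof}

The next lemma shows that the signs cannot be changed without moving $s$.

\begin{lema}\label{lem:beta}
Let $\beta\in\Aut(G)$ preserve $\eps$ and the conjugacy class of $s$. If $\beta_*c_I=c_J$ in $H_4(G;\ZZ)$, then $I=J$.
\end{lema}

\begin{proof}
The subgroup $P_i$ is a normal Sylow subgroup, so $\beta$ preserves it and permutes the four characters which occur in
it. It fixes $1$ and $\eps$. It cannot exchange $x_i$ and $x_i\eps$, since they take different values on $s$. Therefore
$\beta(v_j)=\lambda_jv_j$ for some $\lambda_j\in\FF_{p_i}^*$.

Let $z_0,\dots,z_3$ be the basis dual to $v_0,\dots,v_3$. The five classes
\[
z_0z_1z_2z_3,\qquad z_jz_0\,\delta z_j\quad(j=1,2,3),\qquad z_2z_3\,\delta z_1
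\]
are invariant under $D$, so they belong to $H^4(P_i;\FF_{p_i})^D=H^4(G;\FF_{p_i})$. By~\eqref{eq:pairings}, each of them
takes the value~$1$ on $c_i$. They vanish on $c_k$ for $k\neq i$. If $i$ belonged to exactly one of $I$ and $J$, the
equality $\beta_*c_I=c_J$ would give
\[
\lambda_0\lambda_1\lambda_2\lambda_3=-1,\qquad\lambda_0\lambda_j^2=-1\quad(j=1,2,3),\qquad
\lambda_1\lambda_2\lambda_3=-1.
\]
The first and last equations imply $\lambda_0=1$. The middle ones then imply $(\lambda_1\lambda_2\lambda_3)^2=-1$, which
contradicts the last.
\end{proof}

\subsection{Main results}
\mbox{}

Since $-1$ is a square modulo each $p_i$, for every $I\subset\{1,\dots,r\}$ there is $\sigma_I\in\Aut(\CC)$ with
\[
\chi(\sigma_I)^2\equiv-1\pmod{p_i}\ \text{ for }i\in I,\qquad
\chi(\sigma_I)^2\equiv1\pmod{p_i}\ \text{ for }i\notin I.
\]
We fix any such choice, with $\sigma_\emptyset$ the identity.

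\begin{thm}\label{thm:main}
There is a smooth projective surface $S$ defined over a number field, with ample canonical class and fundamental group
$G$, whose $2^r$ conjugates $S^{\sigma_I}$ have the following properties:
\begin{enumerate}[label=\rm(\arabic*)]
\item\label{m1} they are all simple homotopy equivalent;
\item\label{m2} no two of them are homeomorphic, or even stably homeomorphic.
\end{enumerate}
\end{thm}

\begin{proof}
Let $Y$ be the disjoint union of an Enriques surface over $\overline\QQ$ and of the surfaces which
Lemma~\ref{lem:blocks} provides for $c_1,\dots,c_r$. Give them the $G$-coverings induced from
$\langle s\rangle,P_1,\dots,P_r$. Then $K_Y\otimes\eps_Y$ is a square, and Proposition~\ref{prop:construction} gives
surfaces $S_m$. The conjugate of an Enriques surface is an Enriques surface. By Lemma~\ref{lem:galois}, the class of
$Y^{\sigma_I}$ is $\cE_s+\bar c_I$ for every spin structure. Hence
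\begin{equation}\label{eq:class}
[S_m^{\sigma_I}]=\cE_s+\bar c_I+k[\Kthree].
\end{equation}
The integer $k$ is determined by the signature, so it does not depend on $I$.

We first prove~\ref{m1} for $S=S_m$ with $m$ large. Change the structure group of the universal covering of
$S_m^{\sigma_I}$ by $\alpha_I$. By Lemma~\ref{lem:alpha}, its class becomes $\cE_{s_I}+\bar c_\emptyset+k[\Kthree]$.
Proposition~\ref{prop:star} gives simple homotopy equivalent universal manifolds $M_I$ and $M_I'$, independent of $m$,
with classes $\cE_s+\bar c_\emptyset$ and $\cE_{s_I}+\bar c_\emptyset$. They have the same signature and Euler
characteristic, and so do $S_m$ and $S_m^{\sigma_I}$. For $m$ large, Lemma~\ref{lem:model} gives homeomorphisms
\[
S_m\cong M_I\#k\,\Kthree\#l(\Sph^2\times\Sph^2),\qquad
S_m^{\sigma_I}\cong M_I'\#k\,\Kthree\#l(\Sph^2\times\Sph^2)
\]
with the same $k$ and $l$. Hence $S_m$ and $S_m^{\sigma_I}$ are simple homotopy equivalent. We fix an $m$ which works
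for all $I$ and for which $\sign(S_m)\neq0$.

To prove~\ref{m2}, assume that $S^{\sigma_I}$ and $S^{\sigma_J}$ are stably homeomorphic. By~\ref{gompf} there is a
diffeomorphism between stabilizations of them. It preserves the orientations, since the signatures are equal and
non-zero. It identifies the universal coverings up to some $\beta\in\Aut(G)$.

The automorphism $\beta$ preserves $\eps$. Indeed, $H^2(G;\FF_2)$ injects into the cohomology of a manifold with
fundamental group $G$, so the invariance of $w_2$ gives $(\beta^*\eps+\eps)^2=0$. A class in $H^1(G;\FF_2)$ with zero
square vanishes on every involution. It also vanishes on $P$, and $G$ is generated by $P$ and involutions. So the class
is zero.

The diffeomorphism preserves the spin structures up to an element of $H^1(G;\FF_2)$. Changing the spin structures of all
$(G,\eps)$-manifolds by such an element is an automorphism of $\Omega(G,\eps)$. This automorphism fixes $\cE_s$,
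$\bar c_J$ and $[\Kthree]$, because their representatives have the same class for every spin structure. Stabilization
does not alter the bordism class, so~\eqref{eq:class} yields
\[
\cE_{\beta(s)}-\cE_s=\bar c_J-\beta_*\bar c_I .
\]
The left-hand side is killed by~$2$ and the right-hand side has odd order. Hence both vanish.

By Sylow's theorem, $\beta(s)$ is conjugate to an element of $D$ with $\eps=-1$, and thus to some $s_K$. Suppose that
$i\in K$. Consider the homomorphism $G\to\Delta_8$ which kills $P$ and the $\rho_j$ with $j\neq i$, and sends $s$ to $a$
and $\rho_i$ to $ba$. It commutes with $\eps$ and sends $s_K$ to $b$. Then $\cE_{s_K}=\cE_s$ implies $\cE_b=\cE_a$, against
Proposition~\ref{prop:dihedral}. Therefore $K=\emptyset$, that is, $\beta$ preserves the conjugacy class of $s$. Since
also $\beta_*c_I=c_J$ in $H_4(G;\ZZ)$, Lemma~\ref{lem:beta} gives $I=J$.
\end{proof}

Taking $r=1$ and $p_1=5$ we obtain the smallest of these examples.

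\begin{cor}
There are two conjugate smooth projective surfaces, with fundamental group $(\ZZ/5)^4\rtimes\Delta_8$ of order $10^4$,
which are homotopy equivalent and not homeomorphic.
\end{cor}

\begin{obs}
Homotopy equivalent closed smooth oriented $4$-manifolds with abelian fundamental group are stably
diffeomorphic~\cite[Theorem~B]{KNV}. The group in Theorem~\ref{thm:main} therefore has to be non-abelian.
\end{obs}

\section{Abelian fundamental groups and an open question}\label{sec:abelian}

For abelian groups, the same construction produces conjugates with different homotopy types.

\begin{thm}\label{thm:abelian}
For every odd prime $p$ there is a smooth projective surface $S$ defined over a number field, with ample canonical class
and $\pi_1(S)\cong(\ZZ/p)^4$, such that the following are equivalent for $\sigma,\sigma'\in\Aut(\CC)$:
\begin{enumerate}[label=\rm(\arabic*)]
\item\label{a1} $S^\sigma$ and $S^{\sigma'}$ are homeomorphic;
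\item\label{a2} $S^\sigma$ and $S^{\sigma'}$ are homotopy equivalent;
\item\label{a3} $\chi(\sigma)^4\equiv\chi(\sigma')^4\pmod p$.
\end{enumerate}
In particular, the conjugates of $S$ have exactly $(p-1)/\gcd(4,p-1)$ homotopy types.
\end{thm}

\begin{proof}
Let $G=\FF_p^4$, with a basis $v_j$ indexed by $j\in\ZZ/4$, and let $\eps$ be trivial. Put
\[
c=T(v_0,v_1,v_2,v_3)+\sum_{j\in\ZZ/4}L(v_j,v_{j+1}).
\]
Lemma~\ref{lem:blocks} and Proposition~\ref{prop:construction} give surfaces $S_m$. By Lemma~\ref{lem:galois},
$[S_m^\sigma]=t\bar c+k[\Kthree]$, where $t=\chi(\sigma)^{-2}\in\FF_p^*$. Choose a universal representative of each of the
finitely many classes $t\bar c$. Let $S=S_m$, with $m$ so large that the integers $k$ and $l$ of Lemma~\ref{lem:model}
are positive for all of them. Put $t'=\chi(\sigma')^{-2}$, so that~\ref{a3} means $t'=\pm t$.

The automorphism $v_j\mapsto-v_{j+1}$ sends $c$ to $-c$. If~\ref{a3} holds, we may therefore assume that $S^\sigma$ and
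$S^{\sigma'}$ have the same bordism class. Then both are homeomorphic to the same connected sum, which proves~\ref{a1}.
Clearly~\ref{a1} implies~\ref{a2}.

For the remaining implication we define an invariant of a class $u\in H_4(G;\ZZ)$. Choose a basis $z_0,\dots,z_3$ of
$H^1(G;\FF_p)$, and let $Q(u)=\langle z_0z_1z_2z_3,u\rangle$. For $z\in H^1(G;\FF_p)$, the matrix
$\bigl(\langle z_iz_j\,\delta z,u\rangle\bigr)_{i,j}$ is alternating. Its Pfaffian is a quadratic form in $z$. Let $d(u)$
be the determinant of the polar form of this quadratic form in the chosen basis. A change of basis with determinant
$\lambda$ multiplies $Q(u)$ and the Pfaffian by $\lambda$, and hence multiplies $d(u)$ by $\lambda^4\lambda^2$. If
$Q(u)\neq0$, the element
\[
\mathcal J(u)=d(u)/Q(u)^6\in\FF_p
\]
is thus independent of the basis, and so it is invariant under $\Aut(G)$. Moreover,
$\mathcal J(tu)=t^{8-6}\mathcal J(u)=t^2\mathcal J(u)$.

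In the basis dual to $(v_j)$, formulas~\eqref{eq:pairings} give $Q(c)=1$, and the Pfaffian is
$z(v_0)z(v_2)-z(v_1)z(v_3)$. This form is non-degenerate, so $\mathcal J(c)\neq0$. A homotopy equivalence
$S^\sigma\to S^{\sigma'}$ induces an automorphism of $G$ which sends $tc$ to $\pm t'c$. Therefore
$t^2\mathcal J(c)=t'^2\mathcal J(c)$, which is~\ref{a3}.
\end{proof}

For example, there are three conjugate surfaces with fundamental group $(\ZZ/7)^4$ and pairwise different homotopy types.

Proposition~\ref{prop:construction} reduces the realization of a bordism class by a surface with fundamental group $G$ to
its realization by arbitrary surfaces with $G$-coverings. The surfaces of \S\ref{sec:fermat} suffice for the classes used
here, but we do not know the answer to the following question.

\begin{question}
Let $G$ be a finite group. Is every element of $H_4(G;\ZZ)$ the class $c(S)$ of a smooth projective surface $S$ with
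fundamental group $G$?
\end{question}

\begin{thebibliography}{99}

\bibitem{Abelson}
H.~Abelson, \emph{Topologically distinct conjugate varieties with finite fundamental group}, Topology \textbf{13}
(1974), 161--176.

\bibitem{Arrondo}
E.~Arrondo, \emph{A home-made Hartshorne--Serre correspondence}, Rev. Mat. Complut. \textbf{20} (2007), 423--443.

\bibitem{ACM}
E.~Artal Bartolo, J.I.~Cogolludo-Agust\'in, and J.~Mart\'in-Morales, \emph{Triangular curves and cyclotomic Zariski
tuples}, Collect. Math. \textbf{71} (2020), 427--441.

\bibitem{Charles}
F.~Charles, \emph{Conjugate varieties with distinct real cohomology algebras}, J. Reine Angew. Math. \textbf{630}
(2009), 125--139.

\bibitem{Freedman}
M.H.~Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{FQ}
M.H.~Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton Math. Ser., vol.~39, Princeton Univ. Press, 1990.

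\bibitem{Gompf}
R.E.~Gompf, \emph{Stable diffeomorphism of compact 4-manifolds}, Topology Appl. \textbf{18} (1984), 115--120.

\bibitem{Griffiths}
P.A.~Griffiths, \emph{Hermitian differential geometry, Chern classes, and positive vector bundles}, Global Analysis
(Papers in Honor of K.~Kodaira), Univ. Tokyo Press, 1969, pp.~185--251.

\bibitem{HK93b}
I.~Hambleton and M.~Kreck, \emph{Cancellation of hyperbolic forms and topological four-manifolds}, J. Reine Angew.
Math. \textbf{443} (1993), 21--47.

\bibitem{HK93c}
I.~Hambleton and M.~Kreck, \emph{Cancellation, elliptic surfaces and algebraic structures on certain four-manifolds},
J. Reine Angew. Math. \textbf{444} (1993), 79--100.

\bibitem{Handel}
D.~Handel, \emph{On products in the cohomology of the dihedral groups}, T\^ohoku Math. J. \textbf{45} (1993), 13--42.

\bibitem{KNV}
D.~Kasprowski, J.~Nicholson, and S.~Vesel\'a, \emph{Stable equivalence relations on 4-manifolds}, arXiv:2405.06637.

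\bibitem{KPR}
D.~Kasprowski, M.~Powell, and A.~Ray, \emph{Counterexamples in 4-manifold topology}, EMS Surv. Math. Sci. \textbf{9}
(2022), 193--249.

\bibitem{KT}
R.C.~Kirby and L.R.~Taylor, \emph{A survey of 4-manifolds through the eyes of surgery}, Surveys on surgery theory,
Vol.~2, Ann. of Math. Stud., vol.~149, Princeton Univ. Press, 2001, pp.~387--421.

\bibitem{Kreck}
M.~Kreck, \emph{Surgery and duality}, Ann. of Math. (2) \textbf{149} (1999), 707--754.

\bibitem{Schreieder}
S.~Schreieder, \emph{Multiplicative sub-Hodge structures of conjugate varieties}, Forum Math. Sigma \textbf{2} (2014), e1.

\bibitem{Serre58}
J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de
topolog\'ia algebraica, Mexico City, 1958, pp.~24--53.

\bibitem{Serre64}
J.-P.~Serre, \emph{Exemples de vari\'et\'es projectives conjugu\'ees non hom\'eomorphes}, C. R. Acad. Sci. Paris
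\textbf{258} (1964), 4194--4196.

\bibitem{TeichnerThesis}
P.~Teichner, \emph{Topological four-manifolds with finite fundamental group}, Ph.D. thesis, Universit\"at Mainz, 1992.

\bibitem{TeichnerStar}
P.~Teichner, \emph{On the star-construction for topological 4-manifolds}, Geometric topology (Athens, GA, 1993), AMS/IP
Stud. Adv. Math., vol.~2.1, Amer. Math. Soc., 1997, pp.~300--312.

\bibitem{Wall}
C.T.C.~Wall, \emph{Surgery on compact manifolds}, 2nd ed., Math. Surveys Monogr., vol.~69, Amer. Math. Soc., 1999.

\end{thebibliography}

\end{document}
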